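\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\LP}{\mathrm{LP}}

\title{On Integer Programming with Short Convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jansen and Rohwedder solve integer programs with $n$ variables, $m$ constraints and coefficients bounded by $\Delta$ in time $O(\sqrt m\Delta)^{2m}+O(nm)$. We improve this to $O(\Delta^2+\sqrt m\Delta)^m+O(nm)$, plus the time for the linear relaxation. If $(\min,+)$-convolution takes time $O(N^\kappa)$, then $\Delta^2$ can be replaced by $\Delta^\kappa$. For small coefficients, optimization is thus as fast as the best known feasibility test. Up to logarithmic factors we also obtain the running time $n\cdot O(\sqrt m\Delta)^m$, which they left open, and the running time $n^2+\Delta^{3/2}$ for Unbounded Knapsack. Two reductions, from Subset Sum and from CNF-SAT, give evidence that the remaining factor $m^{m/2}$ is necessary.
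\end{abstract}

\section{Introduction}
A graph with $U$ edges has only $O(U^{3/2})$ triangles. More generally, given $U$ sets of size $k$, the Kruskal--Katona theorem shows that only $O(U^{1+1/k})$ sets of size $k+1$ have all their $k$-subsets among the given ones. In a family that is closed under taking subsets, large sets therefore have few extensions on average.

We apply this principle to integer linear programs (ILPs) of the form
\begin{equation}\label{eq:ilp}
\max\{c^Tx : Ax=b,\ x\in\Z_{\ge0}^n\},
\end{equation}
where $A\in\Z^{m\times n}$ has entries of absolute value at most $\Delta$, $b\in\Z^m$, and $c\in\Z^n$. Papadimitriou~\cite{Pap} gave a pseudo-polynomial algorithm for fixed $m$, and Eisenbrand and Weismantel~\cite{EW} accelerated it with the Steinitz Lemma. Jansen and Rohwedder~\cite{JR} then reached
\[
O(\sqrt m\Delta)^{2m}+O(nm).
\]
They tabulate optimal solutions for $U=O(\sqrt m\Delta)^m$ right-hand sides near each of $b/2,b/4,\dotsc$, and they obtain each table from the previous one by a $(\min,+)$-convolution of length $U$.

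Alman and Vassilevska Williams~\cite{AV} recently showed that such a convolution of length $N$ can be computed in time $O(N^\kappa)$ with $\kappa<2$. The best values we know of are $\kappa=1.99986$ deterministically and $\kappa=1.9602$ with randomization, up to factors polynomial in the bit length; see~\cite{CMZ,Zhou}. Inserted into~\cite{JR}, this gives the current record $O(\sqrt m\Delta)^{\kappa m}$, up to logarithmic factors.

Our tables are of about the same size, but we never convolve them. If ties are broken consistently, every part of an optimal solution is the unique optimum for its own right-hand side. We therefore add a new column to a stored solution only when several parts of the result are already stored. By the principle above, this leaves few candidates. Convolution is needed only for solutions with a constant number of columns, and there it has length $O(\Delta)^m$.

We now state the results. As in~\cite{JR}, arithmetic operations have unit cost. We write $\LP$ for the time to solve the linear relaxation after duplicate columns have been deleted.

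\paragraph{Optimal solutions for ILPs.}
\begin{theorem}\label{th:main}
Fix $\kappa\in(1,2]$ such that the $(\min,+)$-convolution of integer sequences of length $N$ can be computed in time $O(N^\kappa)$. Then (\ref{eq:ilp}) can be solved in time
\[
O(\Delta^\kappa+\sqrt m\Delta)^m+O(nm+\LP).
\]
\end{theorem}
The hypothesis is trivial for $\kappa=2$. For $\Delta^{\kappa-1}\le\sqrt m$ the bound is $O(\sqrt m\Delta)^m$, which was known only for feasibility. For larger $\Delta$ it is $O(\Delta)^{\kappa m}$, so the factor $m^{\kappa m/2}$ disappears. In every range we gain at least $m^{(\kappa-1)m/2}/2^{O(m)}$ over the record.

The algorithm is deterministic apart from its two subroutines. It makes a constant number of calls to convolution, with entries of size $O(n\|c\|_\infty)$, and any dependence of that subroutine on the bit length affects only these calls. The relaxation can be solved in expected time $2^{O(m)}n$~\cite{Cla,MSW}, which is within all our bounds. With Chan's deterministic solver~\cite{Chan}, the term $\sqrt m\Delta$ becomes $\sqrt m\log^3(m)\Delta$.

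\paragraph{Sparse instances.}
Jansen and Rohwedder leave open whether time $n\cdot O(\sqrt m\Delta)^m$ is possible. We achieve this up to a logarithmic factor, and for most $n$ we do better.
\begin{theorem}\label{th:sparse}
Let $A$ have rank $m$, and let $D\le(\sqrt m\Delta)^m$ be the largest absolute value of an $m\times m$ minor of $A$. Then (\ref{eq:ilp}) can be solved in time
\[
2^{O(m)}\cdot nD\cdot\log^{O(1)}(2\Delta)+O(\LP)
\]
and, for every fixed integer $k\ge1$, in time
\[
2^{O(m)}\cdot(n^k+D^{1+1/k})\cdot\log^{O(1)}(2\Delta)+O(\LP).
\]
\end{theorem}

\paragraph{Lower bounds.}
One would like to drop the term $\sqrt m\Delta$ from Theorem~\ref{th:main}. We show that time $2^{o(m\log m)}$ for $\Delta=2$ would give a subexponential algorithm for Subset Sum (Theorem~\ref{th:ss}). We also show that any improvement of the exponent $1/2$ in this term would beat exhaustive search for CNF formulas of length $N^{1+\eta}$, for some $\eta>0$ (Theorem~\ref{th:sat}).

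For constant $m$ and $n=\Theta(\Delta^m)$ we do not improve the exponent of $\Delta$. By the reduction in~\cite{JR}, doing so would improve the fastest known algorithm for Unbounded Knapsack. We do not prove that the best exponent for that problem equals the one for convolution.

\subsection*{Other related work}
For $m=1$, Chan and He~\cite{CH} obtained time $n\Delta\log^{O(1)}\Delta$. Deng, Mao and Zhong~\cite{DMZ} used the downward closure of lexicographically optimal solutions, together with the support bound of Eisenbrand and Shmonin~\cite{ES}, to increase multiplicities within a known support. We take this idea from them. The main new points are a cheap way to enlarge the support and a way to scale solutions without enlarging the tables.

In terms of minors, Gribanov et al.~\cite{Gri} solve (\ref{eq:ilp}) in time $2^{O(m)}D^2\log D$ plus a polynomial in the input size. This corresponds to $k=1$ in Theorem~\ref{th:sparse}. We follow them in measuring distances with an ellipsoid around the columns. Chen, Mao and Zhang~\cite{CMZ} treat the more general problem with upper bounds on the variables. For constant $m$ they reach the exponent $(\max\{\kappa,3/2\}+\varepsilon)m$ of $\Delta$.

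Knop, Pilipczuk and Wrochna~\cite{KPW} excluded time $2^{o(m\log m)}$ under the Exponential Time Hypothesis (ETH), and the feasibility lower bound in~\cite{JR} assumes its strong version. Two recent preprints~\cite{ETH1,ETH2} claim to refute the ETH. Our reductions therefore start from problems that, to our knowledge, these algorithms do not cover.

\section{Preliminaries}
We write $A_i$ for the $i$th column of $A$, $e_i$ for the $i$th unit vector, and $e_J=\sum_{i\in J}e_i$. We assume $\Delta\ge1$ and set
\[
s=\lceil 2m\log_2(4m\Delta)\rceil\ge4 .
\]
Among equal columns we keep one of largest profit. This takes time $O(nm)+O(\Delta)^m$ with buckets, as needed for Theorem~\ref{th:main}, or $ns^{O(1)}$ with a search tree, as needed for Theorem~\ref{th:sparse}. Afterwards $n\le(2\Delta+1)^m$. By Gaussian elimination we may assume that $A$ has rank $m$.

Until Section~\ref{sec:unb} we assume that the relaxation is feasible and bounded. The objective is then bounded for every right-hand side.

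\begin{definition}
For $y,y'\in\Z_{\ge0}^n$ write $y\succ y'$ if $(c^Ty,-\|y\|_1,y_1,\dotsc,y_n)$ is lexicographically larger than the corresponding tuple of $y'$. We call $y$ \emph{canonical} if $y\succ y'$ for all $y'\ne y$ with $Ay'=Ay$.
\end{definition}
Every feasible right-hand side has exactly one canonical solution, and this solution is optimal.

\begin{lemma}[cf.~\cite{ES,DMZ}]\label{lem:can}
If $x$ is canonical, then every integer vector $y$ with $0\le y\le x$ is canonical, and $|\supp(x)|\le s$.
\end{lemma}
\begin{proof}
If $Ay'=Ay$ and $y'\succ y$, then $x-y+y'\succ x$, a contradiction. Let $q=|\supp(x)|$. The vectors $e_J$ with $J\subseteq\supp(x)$ are canonical, so their images are distinct and $2^q\le(2q\Delta+1)^m$. The convex function $t\mapsto 2^{t/m}-2t\Delta-1$ vanishes at $0$ and is positive at $t=2m\log_2(4m\Delta)$. It is thus positive for all larger $t$, and $q\le s$ follows.
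\end{proof}

A \emph{table} is a finite set of vectors in $\Z_{\ge0}^n$, each with at most $s$ nonzero entries. We store vectors as lists of nonzero entries and tables as balanced search trees. In all our tables, handling one vector then takes time $s^{O(1)}$. To \emph{prune} a set means to delete the vectors with more than $s$ nonzero entries and to keep, for each value of $Ay$, only the $\succ$-largest remaining vector $y$. Pruning never deletes a canonical vector.

The next two lemmas are standard, and we prove them in the appendix. A norm is called Euclidean if it comes from an inner product.

\begin{lemma}\label{lem:round}
Let $\|\cdot\|$ be a Euclidean norm with $\|A_i\|\le1$ for all $i$. For every $p\in\R^n$ there is a vector $z$ with $z_i\in\{\lfloor p_i\rfloor,\lceil p_i\rceil\}$ for all $i$ and $\|A(z-p)\|\le\sqrt m/2$. If $p$ is rational and has at most $s$ nonzero entries, such a vector $z=\mathrm{round}(p)$ can be computed deterministically in time $s^{O(1)}$.
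\end{lemma}

\begin{lemma}[cf.~\cite{Gri}]\label{lem:norm}
In time $ns^{O(1)}$ we can compute a Euclidean norm on $\R^m$ such that $\|A_i\|\le1$ for all $i$ and every ball of radius $R$ contains at most $O(1+R/\sqrt m)^m\cdot D$ integer points.
\end{lemma}

From now on $\|\cdot\|$ is this norm. We also need a Euclidean Steinitz Lemma, but only in the analysis.

\begin{theorem}[Banaszczyk~\cite{Ban}]\label{th:ban}
There is an absolute constant $C$ such that any $q$ vectors in $\R^m$ with Euclidean norm at most $1$ and sum $0$ have an ordering in which all partial sums have norm at most $C\sqrt{m+\ln q}$.
\end{theorem}
The recent preprint~\cite{Ste} removes the term $\ln q$. We do not need this improvement.

\section{Algorithm}
We first show how to list the candidates for extending a table. Then we give the dynamic program, which proves Theorem~\ref{th:sparse}, and initialize it by convolution, which proves Theorem~\ref{th:main}. In these steps we assume that the ILP is infeasible or has an optimal solution of $\ell_1$-norm at most
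\[
K=m(m+1)(2m\Delta+1)^m .
\]
Sections~\ref{sec:prox} and~\ref{sec:unb} remove this assumption and the one on the relaxation.

\subsection{Completions}
\begin{definition}
A vector $z$ is a \emph{$k$-completion} of a table $\T$ if $z-e_i\in\T$ for at least $k+1$ different indices $i$.
\end{definition}
The $0$-completions are the at most $n|\T|$ vectors $y+e_i$ with $y\in\T$. For $k\ge1$ the factor $n$ can be avoided. The proof iterates the distinction between high and low degrees that is used for listing triangles~\cite{AYZ}.

\begin{lemma}\label{lem:comp}
For $k\ge1$ we can list a set that contains all $k$-completions of $\T$ in time $s^{k+O(1)}|\T|^{1+1/k}$.
\end{lemma}
\begin{proof}
Let $\T\neq\emptyset$, $\theta=s|\T|^{1/k}$, and $\T_1=\T$. For $r=1,\dotsc,k$ and $u\in\Z_{\ge0}^n$ define
\[
N_r(u)=\{i:u+e_i\in\T_r\},\qquad \T_{r+1}=\{u\in\Z_{\ge0}^n:|N_r(u)|>\theta\}.
\]
Each $\T_r$ is a table. Hence $\sum_u|N_r(u)|\le s|\T_r|$, and the nonempty sets $N_r(u)$ can be built in time $s^{O(1)}|\T_r|$. If $\T_{r+1}$ is nonempty, then $|\T_{r+1}|<s|\T_r|/\theta=|\T_r|\cdot|\T|^{-1/k}$. It follows that $|\T_r|\le|\T|^{1-(r-1)/k}$ and $\T_{k+1}=\emptyset$.

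For every $r\le k$, every $u\notin\T_{r+1}$, and every $J\subseteq N_r(u)$ of size $r+1$, we output $u+e_J$. For a given $r$ the number of outputs is at most
\[
\sum_u|N_r(u)|\,\theta^r\le s|\T_r|\theta^r\le s^{r+1}|\T|^{1+1/k}.
\]

Now let $|I|=k+1$ and $z-e_i\in\T$ for all $i\in I$. In particular, $z\ge e_I$. Take the largest $r\in\{1,\dotsc,k+1\}$ such that $z-e_J\in\T_r$ for all $r$-subsets $J$ of $I$. The value $1$ qualifies and $k+1$ does not. So there is an $(r+1)$-subset $J\subseteq I$ with $u=z-e_J\notin\T_{r+1}$. For each $i\in J$ we have $u+e_i=z-e_{J\setminus\{i\}}\in\T_r$. Thus $J\subseteq N_r(u)$, and $z$ is output.
\end{proof}

\subsection{Dynamic program}
\begin{lemma}\label{lem:dp}
Let $k\ge0$ be an integer with $k=O(\sqrt m)$. Suppose we are given a table $\cS$ that contains all canonical vectors of $\ell_1$-norm at most $k$. Then the ILP can be solved in time
\[
s^{O(1)}(n+|\cS|)+2^{O(m)}s^{k+O(1)}\cdot
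\begin{cases} nD&\text{if }k=0,\\ D^{1+1/k}&\text{if }k\ge1.\end{cases}
\]
\end{lemma}
The rest of this subsection proves the lemma. Let $\ell=O(s^2)$ be the least integer with $(1+1/s)^\ell\ge K$, and set
\[
\lambda_t=\tfrac12(1+1/s)^{t-\ell}\quad(t=0,\dotsc,\ell),\qquad
R=\bigl\lceil 3\sqrt m+2C\sqrt{m+\ln(3s)}\bigr\rceil+k .
\]
To \emph{trim} a set in stage $t$ means to prune it and to delete all $y$ with $\|Ay-\lambda_tb\|>R$.

We scale vectors by the following map $\phi$. Write $y=y^{(1)}+y^{(2)}$, where $y^{(1)}$ consists of the entries equal to $1$ and $y^{(2)}$ of the entries that are at least $2$. Then
\[
\phi(y)=y^{(1)}+\mathrm{round}\bigl((1+1/s)\,y^{(2)}\bigr).
\]
This map preserves supports, and it satisfies
\begin{equation}\label{eq:commute}
\phi(y+e_J)=\phi(y)+e_J\qquad\text{whenever } J\cap\supp(y)=\emptyset .
\end{equation}

\paragraph{The algorithm.}
In stage $0$ we trim $\cS$ and call the result $\T$. In stage $t=1,\dotsc,\ell$ we replace every $y\in\T$ by $\phi(y)$ and then perform $3s$ rounds. A \emph{round} adds to $\T$ the following vectors, all computed from the table at the start of the round, and then trims the result:
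\begin{enumerate}
\item[(a)] the vectors $y+e_i$ and $y-e_i$ for $y\in\T$ and $i\in\supp(y)$;
\item[(b)] the $k$-completions of $\T$, or the superset from Lemma~\ref{lem:comp} if $k\ge1$.
\end{enumerate}
At the end we look up, for each $y\in\T$, a vector $y'\in\T$ with $Ay'=b-Ay$. We return the best sum $y+y'$, or report infeasibility if there is no such pair.

\paragraph{Running time.}
We have $1+R/\sqrt m=O(\sqrt{1+\ln(3s)/m})$ and $(1+\ln(3s)/m)^{m/2}\le\sqrt{3s}$. By Lemma~\ref{lem:norm}, a trimmed table thus has at most $2^{O(m)}\sqrt s\,D$ elements. There are $O(s^3)$ rounds, so the running time follows from Lemma~\ref{lem:comp}.

\paragraph{Correctness.}
Every returned vector is feasible. Assume that the ILP is feasible, and let $x$ be its canonical solution. Since $x$ has the least $\ell_1$-norm among the optimal solutions, $\|x\|_1\le K$. For an integer vector $0\le y\le x$, we say that $\T$ \emph{surrounds} $y$ if
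\[
y+e_J\in\T\qquad\text{for all } J\subseteq\supp(x)\setminus\supp(y)\text{ with }|J|\le k .
\]
The case $J=\emptyset$ is included. All these vectors are at most $x$ and hence canonical. A round can move the surrounded vector by one step.

\begin{lemma}\label{lem:step}
Let $0\le y,y'\le x$ be integer vectors with $\|y-y'\|_1\le1$ and $\|Ay'-\lambda_tb\|\le R-k$. If $\T$ surrounds $y$ before a round of stage $t$, then it surrounds $y'$ after this round.
\end{lemma}
\begin{proof}
Let $J\subseteq\supp(x)\setminus\supp(y')$ with $|J|\le k$, and let $z=y'+e_J$. This vector is canonical and $\|Az-\lambda_tb\|\le R$, so it survives trimming. It remains to show that $z$ is already present or is added. This is clear if $y'=y$. There are three other cases.
\begin{itemize}
\item $y'=y\pm e_i$ with $i\in\supp(y)$ and $i\notin J$. Then (a) produces $z$ from $y+e_J\in\T$.
\item $y'=y-e_i$ with $i\in J$. Then $z=y+e_{J\setminus\{i\}}\in\T$.
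\item $y'=y+e_i$ with $y_i=0$. Then $z=y+e_I$, where $I=J\cup\{i\}$ is disjoint from $\supp(y)$. If $|I|\le k$, then $z\in\T$. Otherwise $|I|=k+1$ and $z-e_j\in\T$ for all $j\in I$, so (b) produces $z$.\qedhere
\end{itemize}
\end{proof}

Call $y$ a \emph{$t$-rounding} if $y_i\in\{\lfloor\lambda_tx_i\rfloor,\lceil\lambda_tx_i\rceil\}$ for all $i$ and $\|Ay-\lambda_tb\|\le\sqrt m/2$. Such a vector exists by Lemma~\ref{lem:round}, and it satisfies $0\le y\le x$.

Since $\lambda_0\|x\|_1\le1/2$, the zero vector is a $0$-rounding. It is surrounded after stage $0$, because the relevant vectors $e_J$ lie in $\cS$ and satisfy $\|Ae_J-\lambda_0b\|\le k+1/2\le R$. We now prove the following induction step for $t\ge1$.
\begin{quote}
If $\T$ surrounds some $(t-1)$-rounding $y$ before stage $t$, then it surrounds every $t$-rounding $y'$ after stage $t$.
\end{quote}

First we check that $\phi(y)\le x$. Entries $y_i\le1$ do not change. If $y_i\ge2$, then $y_i\le\lceil x_i/2\rceil$ gives
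\[
\phi(y)_i\le\lceil3y_i/2\rceil\le2y_i-1\le x_i .
\]
By (\ref{eq:commute}), the scaled table surrounds $\phi(y)$. Since $\|Ay^{(1)}\|\le s$, we have
\[
\|A\phi(y)-\lambda_tb\|\le\Bigl(1+\frac1s\Bigr)\|Ay-\lambda_{t-1}b\|+\frac{\sqrt m}2+\frac{\|Ay^{(1)}\|}s\le3\sqrt m .
\]
Moreover, for each $i$,
\[
|\phi(y)_i-y'_i|\le\bigl|\phi(y)_i-(1+\tfrac1s)y_i\bigr|+(1+\tfrac1s)|y_i-\lambda_{t-1}x_i|+|\lambda_tx_i-y'_i|<4 .
\]
Both $\phi(y)$ and $y'$ are integral and supported in $\supp(x)$. Hence $q=\|\phi(y)-y'\|_1\le3s$.

We can thus walk from $\phi(y)$ to $y'$ in $q$ unit steps. In any order of these steps each coordinate moves monotonically, so the walk stays between $0$ and $x$. Suppose $q\ge1$. Let $v_1,\dotsc,v_q$ be the images of the steps under $A$, and let $\bar v$ be their mean. Order the steps by applying Theorem~\ref{th:ban} to the vectors $(v_j-\bar v)/2$. The image of the walk then stays within distance $2C\sqrt{m+\ln(3s)}$ of the segment from $A\phi(y)$ to $Ay'$. This segment is within $3\sqrt m$ of $\lambda_tb$, so the image of the walk is within $R-k$ of $\lambda_tb$. We apply Lemma~\ref{lem:step} once per round, staying at $y'$ after the first $q$ rounds. This proves the induction step.

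Finally, $\lambda_\ell=1/2$. If $z$ is an $\ell$-rounding, then so is $x-z$. Both are in the last table, and the algorithm returns an optimal solution. This proves Lemma~\ref{lem:dp}.

\begin{proof}[Proof of Theorem~\ref{th:sparse}]
For the first bound apply Lemma~\ref{lem:dp} with $k=0$ and $\cS=\{0\}$. For the second, obtain $\cS$ by pruning the at most $(n+1)^k$ vectors of $\ell_1$-norm at most $k$. For fixed $k$ we have $s^{k+O(1)}\le2^{O(m)}\log^{O(1)}(2\Delta)$.
\end{proof}

\subsection{Convolution}
The $(\max,+)$-convolution of sequences $\alpha$ and $\beta$ has the entries $\max_{i+j=t}(\alpha_i+\beta_j)$. It is the $(\min,+)$-convolution up to signs. To prove Theorem~\ref{th:main} we apply Lemma~\ref{lem:dp} with
\[
k=\max\{k_0,\lceil\sqrt m\rceil\}\le k_0\sqrt m,\qquad\text{where } k_0=\lceil2/(\kappa-1)\rceil\ge2 .
\]
We compute $\cS=\cS_0\cup\dots\cup\cS_k$, starting from $\cS_0=\{0\}$. Here $\cS_j$ is a pruned table of vectors of $\ell_1$-norm exactly $j$ that contains all canonical vectors of this norm. For $j\ge1$ its size is at most $(2j\Delta+1)^m\le(3j\Delta)^m$.

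\paragraph{From $\cS_j$ to $\cS_{j+1}$ for $j<k_0$.}
For each $v\in\Z^m$, consider the pairs $(i,y)$ with $y\in\cS_j$ and $A_i+Ay=v$. If there are any, we choose the one that maximizes
\[
(n+1)(c_i+c^Ty)-i
\]
and put $y+e_i$ into $\cS_{j+1}$. Then we prune.

Let $z$ be canonical with $\|z\|_1=j+1$, and let $i_0=\min\supp(z)$. The pair $(i_0,z-e_{i_0})$ competes for $v=Az$. Since $z$ is optimal, the chosen pair $(i,y)$ satisfies $c^T(y+e_i)=c^Tz$ and $i\le i_0$. If $i<i_0$, then $y+e_i\succ z$, which is impossible. So $i=i_0$, and $y=z-e_{i_0}$ because $\cS_j$ is pruned. Hence $z\in\cS_{j+1}$.

All choices can be made with one convolution. Let $Q=2k_0\Delta+1$. The linear map $\psi(v)=\sum_{r=1}^mQ^{r-1}v_r$ is injective on the integer vectors with $\|v\|_\infty\le k_0\Delta$, and it maps them into an interval of $Q^m$ integers. Put $(n+1)c_i-i$ at position $\psi(A_i)$ of one sequence, and put $(n+1)c^Ty$ at position $\psi(Ay)$ of another. Fill the other positions with a sufficiently negative number. The $(\max,+)$-convolution has the desired maximum at position $\psi(v)$. Its residue modulo $n+1$ gives $i$, and a lookup gives $y$. These $k_0$ steps take time
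\[
O(Q^{\kappa m})+Q^ms^{O(1)}\le O(\Delta)^{\kappa m}.
\]

\paragraph{From $\cS_j$ to $\cS_{j+1}$ for $k_0\le j<k$.}
Let $z$ be canonical with $\|z\|_1=j+1$. If $z$ has an entry $z_i\ge2$, then $z=y+e_i$ with $y\in\cS_j$ and $i\in\supp(y)$. Otherwise $z$ has $j+1$ entries equal to $1$, and it is a $j$-completion of $\cS_j$ by Lemma~\ref{lem:can}. We list both kinds of candidates, keep those of $\ell_1$-norm $j+1$, and prune. By Lemma~\ref{lem:comp} this takes time $s^{j+O(1)}(3j\Delta)^{m(1+1/j)}$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Hadamard's inequality gives $D\le(\sqrt m\Delta)^m\le(k\Delta)^m$. Apart from the convolution steps, the time for building $\cS$ and for Lemma~\ref{lem:dp} is therefore at most
\begin{equation}\label{eq:total}
2^{O(m)}s^{k+O(1)}\max_{k_0\le j\le k}(j\Delta)^{m(1+1/j)} .
\end{equation}
Fix $j$ in this range. We have $s=O(m^2)\log_2(2\Delta)$ and $k+O(1)=O(\sqrt m)$. Also $\sqrt m\le k_0m/j$. Thus
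\[
s^{k+O(1)}\le2^{O(m)}\bigl(\log_2^{O(1)}(2\Delta)\bigr)^{m/j}\le2^{O(m)}\Delta^{m/j}.
\]
As $j^{1/j}\le2$, the term of (\ref{eq:total}) for $j$ is at most $O(j\Delta^{1+2/j})^m$. Now apply the inequality of arithmetic and geometric means to $k_0$ copies of $\Delta^{2/k_0}$ and $j-k_0$ ones. It gives
\[
j\Delta^{2/j}\le k_0\Delta^{2/k_0}+j-k_0\le k_0\bigl(\Delta^{\kappa-1}+\sqrt m\bigr).
\]
Hence (\ref{eq:total}) is at most $O(\Delta^\kappa+\sqrt m\Delta)^m$.
\end{proof}

\subsection{Proximity}\label{sec:prox}
We justify the bound $K$ in the same way as~\cite{JR}.
\begin{theorem}[Eisenbrand and Weismantel~\cite{EW}]
Let (\ref{eq:ilp}) be feasible and bounded, and let $x^*$ be an optimal vertex of its relaxation. Some optimal solution $z^*$ of (\ref{eq:ilp}) satisfies $\|z^*-x^*\|_1\le P:=m(2m\Delta+1)^m$.
\end{theorem}
Compute $x^*$ and set $x^0_i=\max\{0,\lceil x^*_i\rceil-P\}$. Then $z^*\ge x^0$. It thus suffices to solve the ILP with right-hand side $b-Ax^0$ and to add $x^0$ to the result. The vertex $x^*$ has at most $m$ nonzero entries, so $\|x^*-x^0\|_1\le mP$. The optimal solution $z^*-x^0$ of the new ILP therefore has $\ell_1$-norm at most $(m+1)P=K$. If the original ILP is infeasible, so is the new one.

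\subsection{Unbounded solutions}\label{sec:unb}
If the relaxation is infeasible, so is the ILP. If the relaxation is unbounded, there is a rational, and hence an integral, vector $r\ge0$ with $Ar=0$ and $c^Tr>0$. In this case the ILP is unbounded exactly if it is feasible. We decide this by running the algorithm with $c=0$. This completes the proofs of Theorems~\ref{th:main} and~\ref{th:sparse}.

\section{Lower bounds}
Both reductions have to check that many copies of the same numbers agree, using few rows and small entries. For this we combine Lindstr\"om's detecting matrices~\cite{Lin} with Behrend's convexity argument. Detecting matrices were applied to ILPs in~\cite{KPW}, and Behrend's argument was applied to Subset Sum in~\cite{ABHS}.

Fix integers $g,d\ge1$ and $h\ge0$, and write $[d]=\{1,\dotsc,d\}$. A \emph{slot} is a pair $u=(\beta,S)$ with $\beta\in[g]$ and $\emptyset\ne S\subseteq[d]$. Its \emph{level} is $|S|$, and it holds a non-negative integer with $|S|-1+h$ bits. For $d\to\infty$ the slots hold $(1+o(1))g2^d(d/2+h)$ bits in total.

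We encode a value $z$ of $u=(\beta,S)$ by a vector $f_u(z)$. Its $g2^d$ coordinates are the pairs $(\beta',X)$ with $\beta'\in[g]$ and $X\subseteq[d]$. It is zero outside the block $\beta'=\beta$, and inside this block its entries depend only on $X\cap S$. On the odd subsets of $S$ they are zero. On the $2^{|S|-1}$ even subsets of $S$ we choose entries from $\{0,\dotsc,2^h\}$ with sum $z$, by some fixed rule.

\begin{lemma}\label{lem:copies}
Let every slot $u$ have a reference value $z_u$ and any number of copies $z_{u,1},z_{u,2},\dotsc$. All copies equal their reference values if and only if
\begin{align}
\sum_u\sum_j\bigl(f_u(z_{u,j})-f_u(z_u)\bigr)&=0\qquad\text{and}\label{eq:lin}\\
\sum_{u\text{ of level }r}\ \sum_j\bigl(z_{u,j}^2-z_u^2\bigr)&=0\qquad\text{for all }r\in[d].\label{eq:sq}
\end{align}
\end{lemma}
\begin{proof}
Necessity is clear. For $u=(\beta,S)$ define $L_u(v)=\sum_{X\subseteq S}(-1)^{|X|}v_{(\beta,X)}$. Then $L_u(f_u(z))=z$. If $u'=(\beta',S')\ne u$ has level at most $|S|$, then $L_u(f_{u'}(z))=0$. This is obvious for $\beta'\ne\beta$. Otherwise there is an $i\in S\setminus S'$, and the terms for $X$ and $X\triangle\{i\}$ cancel.

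Assume inductively that all copies of level greater than $r$ are correct. They contribute nothing to (\ref{eq:lin}). For a slot $u$ of level $r$, applying $L_u$ to (\ref{eq:lin}) gives $\sum_j(z_{u,j}-z_u)=0$. Consequently
\[
\sum_j(z_{u,j}^2-z_u^2)=\sum_j(z_{u,j}-z_u)^2 .
\]
Now (\ref{eq:sq}) shows that the copies of level $r$ are correct.
\end{proof}

In both reductions $d=O(\log N)$, and the equations (\ref{eq:sq}) have coefficients of size $N^{O(1)}$. As in~\cite{JR}, we replace each of them by one equation per binary digit, linked by integer carries. This needs $O(\log^2N)$ rows in total, with entries of absolute value at most $2$. Integer variables of arbitrary sign are written as differences of non-negative ones.

\subsection{Optimization problem}
The best bound we know of for Subset Sum with $N$ items is $O(2^{0.49N})$~\cite{SS}.

\begin{theorem}\label{th:ss}
Suppose that ILPs with $\Delta\le2$ can be solved in time $2^{o(m\log m)}$ times a polynomial in the input length. Then Subset Sum with $N$ items can be solved in time $2^{o(N)}$ times a polynomial in the input length.
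\end{theorem}
\begin{proof}
Let $T$ be the target. Set $d=\lfloor\frac13\log_2N\rfloor$ and $h=0$, and take the least $g$ for which the slots hold at least $N$ bits. Then $g2^d=O(N/\log N)$. Each item gets its own bit, which says whether it is selected.

For $S\subseteq[d]$, \emph{group} $S$ consists of the slots $(\beta,S)$ with $\beta\in[g]$. It has $O(N^{2/3})$ bits. For an assignment $\alpha$ to these bits, let $w(\alpha)$ be the sum of the selected items. Group $\emptyset$ has no slots, and we give its unique assignment the value $w=-T$.

The ILP chooses a reference assignment for each group, with profit zero. For each ordered pair $(S,S')$ of groups it also chooses a pair $(\alpha,\alpha')$ of assignments, with profit $-w(\alpha)w(\alpha')$. Each choice is modeled by one variable per option and one row saying that these variables sum to $1$. The pairs supply $2^{d+1}$ copies of every slot.

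We impose (\ref{eq:lin}) and (\ref{eq:sq}), which are linear in the variables. Equation (\ref{eq:lin}) reads $F=2^{d+1}F'$, where $F$ sums the encodings of the copies and $F'$ those of the reference values. A group has at most one slot per block, so the coefficients in $F$ are at most $2$ and those in $F'$ at most $1$. To remove the factor $2^{d+1}$, let $H$ be block diagonal with $g$ Hadamard matrices of order $2^d$. Since $HH^T=2^dI$, we can instead require
\[
p=2F',\qquad q=H^Tp,\qquad F=Hq
\]
with new integer vectors $p$ and $q$.

This ILP has $\Delta\le2$, $n=2^{O(N^{2/3})}$, and $m=3g2^d+O(4^d+\log^2N)=O(N/\log N)$. By Lemma~\ref{lem:copies}, its solutions describe exactly the subsets of the items. A subset with sum $W$ has profit $-(W-T)^2$. So the optimum is zero if and only if some subset has sum $T$.
\end{proof}

\subsection{Feasibility problem}
The next theorem matches the exponent of the second term in Theorem~\ref{th:main}. That term dominates only when $\Delta$ is polynomial in $m$, and for $\Delta=m^\gamma$ it equals $2^{O(m)}m^{(1/2+\gamma)m}$. The \emph{length} of a formula is its number of literal occurrences.

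\begin{theorem}\label{th:sat}
Let $\gamma>0$ and $0<\delta<1/2$. Suppose that feasibility of ILPs with $\Delta\le m^\gamma$ can be decided in time $n^{O(1)}m^{(1/2+\gamma-\delta)m}$. Then there is an $\eta>0$ such that satisfiability of CNF formulas with $N$ variables and length at most $N^{1+\eta}$ can be decided in time $O(2^{(1-\eta)N})$.
\end{theorem}
We know of no such algorithm for CNF-SAT. The algorithms that refute the ETH take time $2^{O(N/\sqrt{\log N})}$ for length $O(N)$, as reported in~\cite[Theorem~2.2]{KKN}. This gives nothing at length $N^{1+\eta}$.

\begin{proof}
Let $\eta>0$ be small in terms of $\gamma$ and $\delta$, and let $N$ be large. At most $N^{1-\eta}$ variables occur more than $N^{2\eta}$ times, and at most $N^{1-\eta}$ clauses have more than $N^{2\eta}$ literals. We guess the values of these variables and a true literal in each of these clauses. This yields $2^{o(N)}$ formulas without such variables or clauses. For each of them, split the clauses into $O(N^{1-\eta})$ \emph{bundles} of at most $N^{2\eta}$ clauses.

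Set $d=\lfloor(1-\eta)\log_2N\rfloor$ and $h=\lfloor(\gamma-8\eta)\log_2N\rfloor$. Take the least $g$ for which the slots hold at least $N$ bits, and give each variable its own bit. A bundle \emph{touches} a slot if it contains a variable of that slot. Each bundle touches at most $N^{4\eta}$ slots, and each slot is touched by $O(N^{2\eta}\log N)$ bundles. One of these bundles supplies the reference value of the slot, and the others supply copies.

The ILP has a variable for each bundle and each assignment to the slots it touches that satisfies its clauses. One row per bundle says that these variables sum to $1$. We add (\ref{eq:lin}) and (\ref{eq:sq}). By Lemma~\ref{lem:copies}, the ILP is feasible if and only if the formula is satisfiable.

We have $n=2^{O(N^{4\eta}\log N)}=2^{o(N)}$ and
\[
m=g2^d+O(N^{1-\eta})=\frac{(1+o(1))N}{(1/2+\gamma-17\eta/2)\log_2N}.
\]
The coefficients in (\ref{eq:lin}) have absolute value at most $N^{4\eta}\cdot O(N^{2\eta}\log N)\cdot2^h\le N^{\gamma-\eta}\le m^\gamma$. The assumed algorithm therefore solves all these ILPs in total time $2^{(\rho+o(1))N}$, where
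\[
\rho=\frac{1/2+\gamma-\delta}{1/2+\gamma-17\eta/2}.
\]
For small $\eta$ we have $\rho<1-\eta$.
\end{proof}

\section{Applications}
\subsection{Unbounded Knapsack}
Given $n$ items with positive integer weights at most $\Delta$ and integer profits, we seek a most profitable multiset whose weight does not exceed a given capacity. With a slack variable this is (\ref{eq:ilp}) for $m=1$ and $D\le\Delta$, and the relaxation is trivial. Theorem~\ref{th:sparse} gives a deterministic algorithm with running time
\[
(n^k+\Delta^{1+1/k})\log^{O(1)}(2\Delta)
\]
for every fixed $k$. Up to logarithmic factors, the earlier bounds are $n\Delta$~\cite{CH} and $n+\Delta^\kappa$~\cite{JR}. Let $n=\Delta^\alpha$ with $0<\alpha<\kappa/2$, where $1/\alpha$ is not an integer. Then $k=\lceil1/\alpha\rceil$ improves on both by a polynomial factor, for the values of $\kappa$ known today. For $n=\Delta^{3/4}$, for example, the exponent drops from $7/4$ to $3/2$.

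\subsection{Weighted Set Multicover}
Given $n$ subsets of an $m$-element universe with non-negative integer costs, and a demand for each element, we seek a cheapest multiset of subsets that meets all demands. With $m$ slack variables this is an ILP with $\Delta=1$. Theorem~\ref{th:main} solves it in expected time $2^{O(m)}m^{m/2}+O(nm)$, for arbitrary costs and demands and without fast convolution. The algorithm of~\cite{JR} takes time $2^{O(m)}m^m+O(nm)$, or $2^{O(m)}m^{\kappa m/2}+O(nm)$ with fast convolution.

\appendix
\section*{Omitted proofs}

\paragraph{Rounding a vector.}
\begin{proof}[Proof of Lemma~\ref{lem:round}]
As long as $p$ has more than $m$ fractional entries, the corresponding columns are linearly dependent. As in~\cite{BF}, move $p$ along a kernel vector of $A$ supported on these entries until one of them becomes integral. This preserves $Ap$ and keeps each entry between its original floor and ceiling.

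Round the at most $m$ remaining fractional entries one at a time. Let $v\in\R^m$ be the error so far, and let the next entry, with index $i$, have fractional part $\mu$. Then
\[
\mu\|v+(1-\mu)A_i\|^2+(1-\mu)\|v-\mu A_i\|^2=\|v\|^2+\mu(1-\mu)\|A_i\|^2\le\|v\|^2+\tfrac14 .
\]
So the better of the two choices increases the squared error by at most $1/4$. The final squared error is at most $m/4$. The procedure involves only the nonzero entries of $p$, and it takes time polynomial in their number and in $m\le s$.
\end{proof}

\paragraph{Choosing the norm.}
\begin{proof}[Proof of Lemma~\ref{lem:norm}]
We use the exchange algorithm for optimal designs; see~\cite{MSTX}. Maintain a multiset $J$ of $2m$ columns and the matrix $G=\sum_{j\in J}A_jA_j^T$. Initially $J$ consists of two copies of a basis, so $\det G\ge1$.

If some column has $A_i^TG^{-1}A_i>3$, add it to $J$. This multiplies $\det G$ by $1+A_i^TG^{-1}A_i>4$. For the new matrix $G$, the $2m+1$ numbers $A_j^TG^{-1}A_j$ with $j\in J$ sum to $m$, so one of them is below $1/2$. Removing that column multiplies $\det G$ by $1-A_j^TG^{-1}A_j>1/2$. Each exchange thus at least doubles $\det G$. By the Cauchy--Binet formula, $\det G\le\binom{2m}mD^2\le4^mD^2$. The process therefore stops after $O(m+\log D)=O(s)$ exchanges.

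Set $\|v\|^2=v^TG^{-1}v/3$. Then $\|A_i\|\le1$ for all $i$. The unit ball of this norm has $3^{m/2}\sqrt{\det G}$ times the volume of the standard unit ball, so its volume is at most $O(1/\sqrt m)^mD$.

Every point of $\R^m$ has the form $Ap$, and by Lemma~\ref{lem:round} it is within $\sqrt m/2$ of an integer point. The Voronoi cells of $\Z^m$ for this norm thus have radius at most $\sqrt m/2$, and each has volume $1$. The cells of the integer points in a ball of radius $R$ lie in a ball of radius $R+\sqrt m/2$. Comparing volumes proves the bound.
\end{proof}

\end{document}
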